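\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[T1]{fontenc}
\title[Connective $K$-theory and scalar curvature]{On connective $K$-theory of abelian groups of odd order and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\field}{\mathbb{F}_p}
\newcommand{\hz}{H\zed}
\newcommand{\om}{\widetilde{\Omega}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\kk}{\mathcal{K}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{abstract}
The Gromov--Lawson--Rosenberg conjecture is proved for atoral spin manifolds whose fundamental group is abelian without $2$-torsion. For finite groups, this is the spin analogue, conjectured by Hanke, of his theorem on non-spin manifolds. In particular, the Gromov--Lawson--Rosenberg conjecture holds in all dimensions $\geq 5$ for every abelian group without $2$-torsion which is generated by four elements; four is optimal.

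The proof does not calculate the $ko$-homology of the group. After dividing by classes of positive scalar curvature, a form of Ossa's splitting reduces the problem to the rank one case and to ordinary homology.
\end{abstract}
\maketitle

\section{Introduction}

The Gromov--Lawson--Rosenberg conjecture for a group $\pi$ asserts that a closed connected spin manifold $M$ of dimension $n\geq5$ with fundamental group $\pi$ has a metric of positive scalar curvature if and only if its index in $KO_n(C^*\pi)$ vanishes. Abelian groups are a basic test case. Schick's counterexample \cite{schick} has $\pi=\zed^4\times\zed/3$ and is bordant to a $5$-torus. It is therefore natural to consider \emph{atoral} manifolds: those for which all $n$-fold cup products of classes in $H^1(M;\zed/q)$ vanish, whenever $q$ is a power of a prime dividing the order of the torsion subgroup of $\pi$.

For abelian groups of odd order, the conjecture is known in the cyclic case \cite{rosenberg,ks,bgs} and in the elementary abelian case of rank two \cite{schultz,bg}. Atoral manifolds with elementary abelian fundamental group were studied by Botvinnik and Rosenberg \cite{br1,br2}; their argument was corrected and completed by Hanke \cite{hanke1}, who showed that the bordism of these groups is generated by products of lens spaces. For arbitrary abelian groups of odd order, Hanke \cite{hanke2} proved that atoral \emph{non-spin} manifolds admit positive scalar curvature, and conjectured the same for spin manifolds with vanishing $\alpha$-invariant. The non-spin problem lies in ordinary homology, whereas the spin problem lies in connective $K$-homology, which is hard to calculate for such groups. (Compare the recent treatment of $\zed/4\times\zed/4$ in \cite{bghr}.)

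This paper proves Hanke's conjecture, and allows free abelian factors: an atoral closed spin manifold of dimension $\geq5$, whose fundamental group is abelian without $2$-torsion, admits positive scalar curvature if and only if its index vanishes (Theorem \ref{thm:glr}). The hypothesis of atorality is automatic when $\pi$ is generated by fewer than $n$ elements (Corollary \ref{cor:rank}). The result appears to be new even for $\zed/p^2\times\zed/p^2$. There is also a consequence for finite groups with abelian odd Sylow subgroups (Corollary \ref{cor:sylow}).

The guiding idea is taken from Powell's work \cite{powell} on elementary abelian groups, which revisits Ossa's theorem \cite{ossa} and results of Bruner and Greenlees \cite{bruner_greenlees}. Connective $K$-theory is treated as a functor of the group; one part of it is governed by the Milnor derivations in ordinary homology, and the rest is controlled by the rank one case. Here this idea is applied not to $ko\wedge BA$ but to a quotient of it, obtained by coning off classes of positive scalar curvature in all cyclic factors of $A$ except the smallest. The key observation is that this quotient has a splitting of Ossa's type, whatever the exponent of $A$ (Proposition \ref{prop:ossa}). Naturality in $A$ then supplies the remaining manifolds (Theorem \ref{thm:smash}).

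Two further ingredients have antecedents. The gluing of metrics in Section \ref{sect:quotients} is a version of F\"uhring's construction \cite{fuhring} and of the Toda bracket arguments of \cite{br1}. The use of derivations and of products of lens spaces in Section \ref{sect:milnor} follows Hanke \cite{hanke2}. Proofs are included for both. Nothing is claimed about the classes of tori, nor about the prime $2$.

\tableofcontents

\section{Background}

\subsection{Positive classes}

Write $\Omega$ for the spectrum $MSpin$ and $\alpha:\Omega\to ko$ for the Atiyah--Bott--Shapiro orientation. This is a map of commutative ring spectra \cite{joachim}; modules are understood in the sense of \cite{ekmm}.

\begin{defn}
A class in $\Omega_n(X)$ is \emph{positive} if it is represented by a manifold, possibly empty or disconnected, which admits positive scalar curvature.
\end{defn}

The positive classes form a subfunctor $\Omega^+_*(X)\subset\Omega_*(X)$. For an abelian group $A$, the subgroup $\Omega^+_*(BA)$ is an ideal for the Pontrjagin product. The following results are used.

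\begin{thm}\label{thm:known}\
\begin{enumerate}
\item \cite{gl,rosenberg} A closed connected spin manifold $M$ of dimension $n\geq5$ admits positive scalar curvature if and only if its class in $\Omega_n(B\pi_1M)$ is positive. In this case its index vanishes.
\item \cite{stolz} Every class in the kernel of $\alpha:\Omega_n\to ko_n$ is positive. (The kernel is zero for $n\leq4$.)
\item \cite{ks,bgs} The Gromov--Lawson--Rosenberg conjecture holds for cyclic groups of odd order.
\end{enumerate}
\end{thm}

From now on, until Section \ref{subsect:glr}, an odd prime $p$ is fixed and all spectra and bordism groups are localized at $p$. For a $p$-torsion class, this does not affect positivity.

\begin{nota}
For a commutative ring spectrum $R$ and a finite or countable sequence $P=(P_1,P_2,\ldots)$ in $\pi_*R$, let $R/P$ be the colimit over $N$ of the modules $R/P_1\wedge_R\cdots\wedge_RR/P_N$. The sequence need not be regular.
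\end{nota}

\begin{lem}\label{lem:coefficients}
There is an isomorphism $\Omega_*\cong\zed_{(p)}[\beta,\gamma_2,\gamma_3,\ldots]$, where $|\beta|=4$, $|\gamma_j|=4j$ and each $\gamma_j$ is positive. Moreover, $ko_*=\zed_{(p)}[\beta]$ and there are equivalences of modules $\Omega/(\gamma_2,\gamma_3,\ldots)\simeq ko$ and $ko/\beta\simeq\hz$.
\end{lem}

\begin{proof}
The ring $\Omega_*$ is polynomial on one generator in each degree $4j>0$, and the first of these maps to a polynomial generator of $ko_*$. Subtracting multiples of powers of $\beta$ puts the others in the kernel of $\alpha$, so that they are positive. They act trivially on $ko$, hence $\alpha$ extends over the quotient. The extension is an isomorphism on homotopy, since the sequence is regular.
\end{proof}

\subsection{Cyclic groups}

Let $k>1$ be a power of $p$ and let $C_k\subset S^1$ be the group of $k$th roots of unity. Write $x\in H^1(BC_k;\zed/k)$ for the standard generator. Choose a complex orientation of $\Omega$ and let $y\in\Omega^2(BC_k)$ be the Euler class of the tautological character; its images in $ko$-cohomology and ordinary cohomology are also written $y$. The $k$-series is $[k](y)=\sum_{i\geq0}a_iy^{i+1}$, with $a_0=k$ and $|a_i|=2i$.

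Smash products with spaces are reduced, unless a disjoint basepoint is added. The Gysin sequence of $BC_k\to\mathbb{C}P^\infty$ is a cofibre sequence of $\Omega$-modules
\begin{equation}\label{eqn:gysin}
\bigvee_{j\geq1}\Sigma^{2j-1}\Omega\longrightarrow\bigvee_{j\geq0}\Sigma^{2j+1}\Omega
\xrightarrow{(\ell_j)}\Omega\wedge BC_k\xrightarrow{(y^j)}\bigvee_{j\geq1}\Sigma^{2j}\Omega .
\end{equation}
Up to an immaterial sign, the first map sends the $j$th generator to $\sum_ia_i\ell_{j-1-i}$, hence it is injective on homotopy. The classes $\ell_j$ therefore generate $\om_*(BC_k)$ over $\Omega_*$; likewise, they generate $\widetilde{ko}_*(BC_k)$ over $ko_*$. They satisfy
\[
\ell_j\cap y=\ell_{j-1},\qquad\langle xy^j,\ell_j\rangle=1,
\]
and $\ell_0$ is the class of a circle. In particular, $-\cap y$ is surjective on $\om_*(BC_k)$.

\begin{lem}\label{lem:cyclic}
For $n\geq2$, every class in $\om_n(BC_k)$ is positive.
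\end{lem}

\begin{proof}
The group is zero for even $n$ and is generated by a lens space for $n=3$. For $n\geq5$, a class is represented by a connected manifold with fundamental group $C_k$. The class is $p$-torsion and $KO_n(\mathbb{R}[C_k])$ has no odd torsion, so Theorem \ref{thm:known}(3) applies.
\end{proof}

\subsection{Abelian $p$-groups}

\begin{nota}
Let $A=C_{k_1}\times\cdots\times C_{k_r}$, where $1<k_1\leq\cdots\leq k_r$ are powers of $p$. Put $k=k_1$, and let $s$ be the number of indices with $k_i=k$.
\begin{enumerate}
\item The classes $x$, $y$, $\ell_0$ of the $i$th factor are written $x_i$, $y_i$, $e_i$. For a set $U$ of indices, $x_U$, $y_U$, $e_U$ are the corresponding products.
\item For a monomial $\omega$ in the $x_i$ and $y_i$, and $z\in\Omega_*(BA)$, the characteristic number $\langle\omega,z\rangle$ is taken in $\zed/k$.
\item For $U\neq\emptyset$, let $Y_U=\bigwedge_{i\in U}BC_{k_i}$; let $Y=Y_{\{1,\ldots,r\}}$.
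\end{enumerate}
\end{nota}

The stable splitting of a product gives $\om_*(BA)=\bigoplus_U\om_*(Y_U)$. The projection $\eps$ onto $\om_*(Y)$ is an alternating sum of maps induced by endomorphisms of $A$, hence it preserves positivity. If $\omega$ involves every index, then $\langle\omega,\eps z\rangle=\langle\omega,z\rangle$. By the Hurewicz theorem, $\om_n(Y)=0$ for $n<r$, and
\begin{equation}\label{eqn:bottom}
z=\pm\langle x_1\cdots x_r,z\rangle\,e_1\cdots e_r\qquad\text{for }z\in\om_r(Y)\cong\zed/k.
\end{equation}

\begin{defn}
A \emph{lens product} in $\Omega_*(BA)$ is a Pontrjagin product of classes $\phi_*\ell_j$, where each $\phi$ is a homomorphism from a cyclic $p$-group to $A$.
\end{defn}

\begin{lem}\label{lem:lens_positive}
Every lens product of degree $n>r$ is positive.
\end{lem}

\begin{proof}
If some factor has degree $\geq3$, use Lemma \ref{lem:cyclic}. Otherwise the class is a product of $n$ elements of $\om_1(BA)\cong A$. Since $p$ is odd, this product factors through $\Lambda^nA=0$.
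\end{proof}

\section{Quotients by positive classes}\label{sect:quotients}

This section shows that no information on positivity is lost by dividing by positive classes in the derived sense. This is the only place where metrics are constructed.

\subsection{Gluing metrics}

Let $P_1,\ldots,P_N$ be closed spin manifolds over $BA$. For $I\subset\{1,\ldots,N\}$, write $P_I=\prod_{i\in I}P_i$; products are mapped to $BA$ using its group structure. Following \cite{baas}, a \emph{nullbordism with singularities $P$} of a closed manifold $M$ is a compact spin manifold with corners $W$ over $BA$, with
\[
\partial W=M\sqcup(\partial_1W\cup\cdots\cup\partial_NW),
\]
together with decompositions $\bigcap_{i\in I}\partial_iW\cong P_I\times W_I$ which are compatible with the inclusions of faces and with collars.

The collars give functions $t_i:W\to[0,1]$, equal to $1$ near $M$, and decompositions
\[
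W^I:=\{t_i<1\text{ for all }i\in I\}\cong P_I\times W_I\times[0,1)^I.
\]
On $W^I$, all the functions $t_j$ are constant along $P_I$.

\begin{lem}\label{lem:gluing}
(Cf. \cite{fuhring}.) Suppose that each $P_i$ has a metric $g_i$ of positive scalar curvature. If $M$ has a nullbordism with singularities $P$, then its class in $\Omega_*(BA)$ is positive.
\end{lem}

\begin{proof}
Choose a smooth function $f$ on $[0,1]$ with $f(0)=2$, $f'<0$ on $[0,\frac12)$ and $f=0$ on $[\frac12,1]$. Then $M'=\{\sum_if(t_i)=1\}$ is a closed hypersurface in the interior of $W$, and is bordant to $M$ over $BA$. At each point of $M'$, some $t_i$ is less than $\frac12$.

For each $I$, including $I=\emptyset$, choose a metric $g^I$ on $W^I$ which is the product of $\sum_{i\in I}g_i$ with a metric on $W_I\times[0,1)^I$. Let $\mu:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac78]$ and to $0$ near $1$, and put
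\[
g=\sum_I\Big(\prod_{i\in I}\mu(t_i)\prod_{i\notin I}(1-\mu(t_i))\Big)g^I.
\]
Where $t_i<\frac78$ for all $i\in I$, only the terms indexed by supersets of $I$ contribute, so that $(P_I,\sum_{i\in I}g_i)$ is a Riemannian factor of $g$.

Let $\lambda:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,1]$. For $0<\delta<1$, restrict the metric $g+\sum_i(\delta^{2\lambda(t_i)}-1)g_i$ to $M'$. Consider a point of $M'$ and let $I$ be the set of indices with $t_i<\frac78$ there. Near this point the metric is a multiply warped product
\[
g_V+\sum_{i\in I}\delta^{2\lambda(t_i)}g_i\qquad\text{on }V\times P_I,
\]
where $g_V$ is independent of $\delta$ and the $t_i$ are functions on $V$. The warping functions contribute to the scalar curvature only through the first two derivatives of their logarithms. Hence the scalar curvature is
\[
\sum_{i\in I}\delta^{-2\lambda(t_i)}\,\mathrm{scal}(g_i)+O(1+|\log\delta|^2).
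\]
Some $\lambda(t_i)$ equals $1$ at each point. By compactness, the scalar curvature is positive on all of $M'$ when $\delta$ is small.
\end{proof}

\subsection{Quotients of $ko\wedge BA_+$}

The spectra $\Omega\wedge BA_+$ and $ko\wedge BA_+$ are commutative ring spectra under the Pontrjagin product.

\begin{prop}\label{prop:quotient}
Let $P$ be a finite or countable sequence in $\Omega^+_*(BA)$. Every class in the kernel of
\[
\Omega_*(BA)\longrightarrow\pi_*\big((ko\wedge BA_+)/P\big)
\]
is positive.
\end{prop}

\begin{proof}
Put $R=\Omega\wedge BA_+$. By Lemma \ref{lem:coefficients}, the target is the homotopy of the quotient of $R$ by $P$ together with the positive classes $\gamma_j$. A class which dies there already dies in a quotient $R/(P_1,\ldots,P_N)$ by finitely many positive classes. After multiplying by integers prime to $p$, these are represented by manifolds of positive scalar curvature, and the vanishing holds before localization.

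Now $R$ is the Thom spectrum of the multiplicative bordism theory of spin manifolds over $BA$, and $R/(P_1,\ldots,P_N)$ represents the corresponding Baas--Sullivan theory. To recall why, observe that the quotient is the total cofibre of the cube $I\mapsto\Sigma^{\dim P_I}R$ whose edges are the multiplications by the $P_i$. The Pontrjagin--Thom collapse, applied to product embeddings of the faces $P_I\times W_I$, maps the Baas--Sullivan groups to the homotopy of this total cofibre. It carries the exact sequence of \cite{baas} for adjoining $P_N$ to the exact sequence of the cofibre of multiplication by $P_N$. It is therefore an isomorphism, by induction on $N$ and the five lemma.

Thus a class in the kernel has a nullbordism with singularities, and Lemma \ref{lem:gluing} applies.
\end{proof}

\section{Milnor derivations and lens products}\label{sect:milnor}

The purpose of this section is to realize certain mod $p$ characteristic numbers by lens products (Corollary \ref{cor:mod_p}). Recall that $H^*(BA;\field)=\Lambda(x_1,\ldots,x_r)\otimes\field[y_1,\ldots,y_r]$.

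\begin{defn}
For $t\geq0$, let $Q_t$ be the derivation of $H^*(BA;\field)$, of odd degree, which sends $x_i$ to $y_i^{p^t}$ for $i\leq s$ and vanishes on all the other generators.
\end{defn}

When $A$ is elementary abelian, these are the Milnor derivations.

\begin{prop}\label{prop:constraints}
(Cf. \cite{hanke2}.) For $z\in\Omega_*(BA)$, $t\geq0$ and $\omega\in H^*(BA;\field)$, the number $\langle Q_t\omega,z\rangle\in\field$ is zero.
\end{prop}

\begin{proof}
Let $M$ be a closed oriented $n$-manifold over $BA$ and let $\Pi\subset H^*(M;\field)$ be the subring generated by the Pontrjagin classes. It is shown by induction on $t$ that
\[
\langle Q_t(\omega)\,\theta,[M]\rangle=0\qquad\text{for all }\omega\text{ and all }\theta\in\Pi;
\]
the classes need not be homogeneous.

The Bockstein of $\zed/k$-cohomology is a derivation. It vanishes on reductions of integral classes, and its image pairs trivially with $[M]$. Up to a uniform sign it sends $x_i$ to $(k_i/k)y_i$, so it reduces modulo $p$ to $Q_0$. Since $\omega$ lifts to $\zed/k$ and $\theta$ lifts to $\zed$, this gives the case $t=0$.

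The total reduced power $\pow$ satisfies $\pow x_i=x_i$ and $\pow y_i=y_i+y_i^p$, whence $\pow Q_t=(Q_t+Q_{t+1})\pow$. By the Wu formula, there is $v\in\Pi$ such that $\langle\pow u,[M]\rangle=\langle uv,[M]\rangle$ for all $u$. Therefore
\[
\big\langle(Q_t+Q_{t+1})(\pow\omega)\cdot\pow\theta,[M]\big\rangle=\langle Q_t(\omega)\,\theta v,[M]\rangle=0.
\]
As $\pow$ is an automorphism of $\Pi$ and of $H^*(BA;\field)/H^{>n}$, the inductive step follows.
\end{proof}

\begin{prop}\label{prop:lens_span}
(Cf. \cite{jw,hanke2}.) Let $n>0$. A linear form on $H^n(BC_k^s;\field)$ which vanishes on the images of all the $Q_t$ is a linear combination of the forms defined by the classes
\[
\phi_*(\ell_{j_1}\times\cdots\times\ell_{j_q}),\qquad q\geq1,\quad\phi:C_k^q\to C_k^s.
\]
\end{prop}

\begin{proof}
Let $J$ be the sum of the images of the $Q_t$; it is a module over $\field[y_1,\ldots,y_s]$. By linear duality, it suffices to show that a class $\omega$ of degree $n$ which is annihilated by all the displayed classes lies in $J$. The classes with $q$ factors only see the component of exterior degree $q$. So it may be assumed that $\omega=\sum_{|S|=q}x_S\,\omega_S$, with $\omega_S$ polynomial in the $y_i$, and that $\phi^*\omega=0$ for all $\phi:C_k^q\to C_k^s$. (For $q=0$, this holds because $n>0$.) By Proposition \ref{prop:constraints}, $\omega$ may be modified by elements of $J$.

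For $l\notin S$, let $E(S,l)$ be the $\field$-span of the $y_i$ with $i\in S$ and $i<l$. The polynomial
\[
F(T)=\prod_{a\in E(S,l)}(T-a)
\]
is additive, so has the form $\sum_tb_tT^{p^t}$. The derivation $\sum_tb_tQ_t$ takes values in $J$ and sends $x_i$ to $F(y_i)$. Applying it to $x_lx_S$ shows that
\[
F(y_l)\,x_S+\sum_{i\in S,\ i>l}\pm F(y_i)\,x_{(S\cup\{l\})\setminus\{i\}}\ \in J.
\]
The sets occurring in the sum have smaller sum of elements than $S$. By descending induction on this sum and division by the monic polynomials $F(y_l)$, it can be arranged that
\[
\deg_{y_l}\omega_S<|E(S,l)|\qquad\text{for all }S\text{ and all }l\notin S.
\]

Suppose that $\omega\neq0$ and choose $S$ with $\omega_S\neq0$ and with maximal sum of elements. Every matrix over $\field$ is the reduction of a homomorphism $\phi$. Use those $\phi:C_k^S\to C_k^s$ for which $\phi^*$ fixes $y_i$, for $i\in S$, and sends $y_l$, for $l\notin S$, to an arbitrary element of $E(S,l)$. The same substitution applies to the $x_i$. If $\phi^*x_{S'}\neq0$, there is a bijection $S'\to S$ which does not increase any index. By maximality, $\phi^*\omega=x_S\,\phi^*\omega_S$. Thus $\omega_S$, as a polynomial in the $y_l$ with $l\notin S$, vanishes on $\prod_lE(S,l)$. The degree bounds force $\omega_S=0$, a contradiction.
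\end{proof}

\begin{defn}
A monomial in the $x_i$ and $y_i$ is \emph{admissible} if it involves every index and if, for each $l>s$, its factor of index $l$ is $x_l$ or $y_l$. A class $z\in\om_*(Y)$ is \emph{reduced} if $\langle\omega,z\rangle$ is divisible by $p$ for every admissible $\omega$.
\end{defn}

\begin{cor}\label{cor:mod_p}
For $n>r$, every class in $\om_n(Y)$ is the sum of a positive class and a reduced class.
\end{cor}

\begin{proof}
Let $z\in\om_n(Y)$ and $L=\{s+1,\ldots,r\}$. For $D\subset L$, consider the linear form
\[
u_D:\omega\mapsto\langle\omega\,y_D\,x_{L\setminus D},z\rangle\qquad\text{on }H^*(BC_k^s;\field).
\]
It is zero in degree $0$, since $z\in\om_*(Y)$. It vanishes on the images of the $Q_t$ by Proposition \ref{prop:constraints}, since $Q_t$ kills the generators with index in $L$. By Proposition \ref{prop:lens_span}, it is a combination of the forms defined by classes $\phi_*(\ell_{j_1}\times\cdots\times\ell_{j_q})$.

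For each such class, extend $\phi$ to $\phi':C_k^q\to A$ as follows. The component of index $l\in D$ is the first projection followed by the inclusion $C_k\subset C_{k_l}$; the components of index in $L\setminus D$ are trivial. Put
\[
\zeta=\phi'_*(\ell_{j_1+|D|}\times\ell_{j_2}\times\cdots\times\ell_{j_q})\cdot e_{L\setminus D}.
\]
Modulo $p$, for $l\in D$ the class $x_l$ pulls back to zero on $\zeta$ and $y_l$ pulls back to the class $y$ of the first factor. For $l\in L\setminus D$, the class $y_l$ pulls back to zero. Hence $\langle\omega\,y_{D'}x_{L\setminus D'},\zeta\rangle$ vanishes modulo $p$ for $D'\neq D$, and for $D'=D$ it is $\langle\omega,\phi_*(\ell_{j_1}\times\cdots\times\ell_{j_q})\rangle$, up to a sign independent of $\omega$.

Thus $z$ has the same admissible numbers modulo $p$ as a combination of classes $\eps\zeta$. These are positive by Lemma \ref{lem:lens_positive}.
\end{proof}

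\section{Reduction to rank one}\label{sect:ossa}

A quotient of $ko\wedge Y$ is now constructed and analysed. In this section, smash products of $ko$-modules are formed over $ko$.

\subsection{The quotient of a cyclic factor}

\begin{nota}
For $1\leq i\leq r$, let
\begin{enumerate}
\item $B_i=ko\wedge BC_{k_i}$;
\item $\cc_i$ be the cofibre of the map $\Sigma^5ko\vee\bigvee_{j\geq1}\Sigma^{2j+1}ko\to B_i$ given by the classes $\beta\ell_0,\ell_1,\ell_2,\ldots$, which are positive by Lemma \ref{lem:cyclic};
\item $K_i$ be the cofibre of $(k_i,\beta):\Sigma ko\vee\Sigma^5ko\to\Sigma ko$.
\end{enumerate}
\end{nota}

Since $ko/\beta\simeq\hz$, there is a cofibre sequence
\begin{equation}\label{eqn:K}
\Sigma\hz\longrightarrow K_i\longrightarrow\Sigma^2ko\longrightarrow\Sigma^2\hz,
\end{equation}
in which the last map is, up to sign, $k_i$ times the canonical map.

\begin{lem}\label{lem:C}
There is an equivalence $\cc_i\simeq K_i\vee\bigvee_{j\geq2}\Sigma^{2j}ko$ with the following properties.
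\begin{enumerate}
\item The component $B_i\to\Sigma^{2j}ko$ is $y_i^j$, and the composite $B_i\to K_i\to\Sigma^2ko$ is $y_i$.
\item The $\zed/k$-module $\pi_*(\hz/k\wedge K_i)$ is free on three classes, of degrees $1$, $2$ and $6$. The dual classes pull back to $x_i$, $y_i$ and $c_iy_i^3$, where $c_i\in\zed_{(p)}$ is divisible by $k_i/p$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{eqn:gysin}), $\cc_i$ has a cell $e$ of dimension $1$, cells $f_j$ of dimension $2j$ attached by $a_{j-1}e$ for $j\geq1$, and a cell $g$ of dimension $6$ attached by $\beta e$. The map $B_i\to\cc_i$ has component $y_i^j$ on $f_j$ and component zero on $g$.

For $j\geq2$, the element $a_{j-1}\in ko_*$ has positive degree, hence is divisible by $\beta$. Replacing $f_j$ by $h_j=f_j-(a_{j-1}/\beta)g$ makes its attaching map zero. This gives the splitting, with $K_i$ formed by $e$, $f_1$ and $g$. In the new basis, the components of $B_i\to\cc_i$ on $f_1$ and $h_j$ are $y_i$ and $y_i^j$, and that on $g$ is $\sum_{j\geq2}(a_{j-1}/\beta)y_i^j$.

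Modulo $\beta$ and $k$, the attaching maps of $K_i$ vanish, and the last expression becomes $c_iy_i^3$, where $a_2=c_i\beta$. In any formal group law, the coefficient of $y^3$ in $[k_i](y)$ is a linear combination of $\binom{k_i}{2}$ and $\binom{k_i}{3}$. Both are divisible by $k_i/p$.
\end{proof}

The class $h_j\in\pi_{2j}\cc_i$ is the generator of the summand $\Sigma^{2j}ko$.

\subsection{A form of Ossa's theorem}

The first factor, which has the smallest order, is left undivided.

\begin{prop}\label{prop:ossa}
(Cf. \cite{ossa,powell}.) There is an equivalence of $ko$-modules
\[
B_1\wedge K_2\wedge\cdots\wedge K_r\simeq\Sigma^{2(r-1)}B_1\vee G,
\]
where $G$ is an $\hz$-module and the projection to the first summand is induced by the maps $K_i\to\Sigma^2ko$. For $r=2$, the homotopy of $G$ is concentrated in even degrees.
\end{prop}

\begin{proof}
The $\hz$-module $\hz\wedge B_1$ is equivalent to $\bigvee_{j\geq0}\Sigma^{2j+1}\hz/k$, so its identity map is annihilated by $k$, hence by $k_i$. Therefore the last map of (\ref{eqn:K}) becomes null after smashing with $B_1$, and
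\[
B_1\wedge K_i\simeq\Sigma^2B_1\vee\Sigma(\hz\wedge B_1).
\]
This is the case $r=2$. The general case follows by iteration, since the smash product of an $\hz$-module with a $ko$-module is an $\hz$-module.
\end{proof}

\begin{nota}
For a set of indices $U$ containing $1$, let $\mm_U=B_1\wedge\bigwedge_{i\in U\setminus\{1\}}\cc_i$. For $z\in\om_*(Y_U)$, let
\begin{enumerate}
\item $\bar z\in\pi_*\mm_U$ be the image of $z$;
\item $w(z)$ be the component of $\bar z$ in the summand $B_1\wedge\bigwedge_{i\in U\setminus\{1\}}K_i$;
\item $\rho(z)\in\om_*(BC_k)$ be the class obtained by applying $y_i:\Omega\wedge BC_{k_i}\to\Sigma^2\Omega$ to each factor of index $i\neq1$.
\end{enumerate}
Write $\Delta:C_k\to\prod_{i\in U}C_{k_i}$ for the product of the inclusions.
\end{nota}

Since $\Delta^*y_i=y$, there is an identity, for $u\in\om_*(BC_k)$ and $\eps$ the projection onto $\om_*(Y_U)$:
\begin{equation}\label{eqn:diagonal}
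\rho(\eps\Delta_*u)=u\cap y^{|U|-1}.
\end{equation}

\begin{cor}\label{cor:detection}
Let $z\in\om_*(Y)$. Then $w(z)=0$, provided that
\begin{enumerate}
\item $\rho(z)$ maps to zero in $\widetilde{ko}_*(BC_k)$;
\item $\langle x_1y_1^j\,\omega_2\cdots\omega_r,z\rangle=0$ for all $j\geq0$ and all $\omega_i\in\{x_i,y_i,c_iy_i^3\}$.
\end{enumerate}
If $r=2$ and $z$ has odd degree, the first condition suffices.
\end{cor}

\begin{proof}
By Proposition \ref{prop:ossa} and the first condition, $w(z)$ lies in $\pi_*G$. This gives the last statement. The Hurewicz map $G\to\hz\wedge G$ is split injective, so it remains to see that $w(z)$ has trivial Hurewicz image. The classes $x_1y_1^j$ give the equivalence $\hz\wedge B_1\simeq\bigvee_j\Sigma^{2j+1}\hz/k$. By Lemma \ref{lem:C}(2), the Hurewicz image thus lies in a free $\zed/k$-module, and its coordinates are the numbers in the second condition, up to sign.
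\end{proof}

\begin{prop}\label{prop:normal_form}
Let $n>r\geq2$. Modulo positive classes, every element of $\om_n(Y)$ is congruent to a reduced class $z$ with $w(z)=0$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:mod_p}, start with a reduced class $z$. It will be modified by positive classes which are divisible by $p$ or by $\beta$, so that it stays reduced.

For $D\subset\{2,\ldots,r\}$, with complement $D^c$ in this set, let $\omega_{j,D}=x_1y_1^jy_Dx_{D^c}$. This monomial is admissible. If it has degree $n$, consider the lens product
\[
\zeta_{j,D}=\Delta_*(\ell_{j+|D|})\cdot e_{D^c},
\]
where $\Delta$ is taken for the set $\{1\}\cup D$. On this class $y_i$ vanishes for $i\in D^c$, and $x_1x_i$ vanishes for $i\in D$. Hence $\langle\omega_{j',D'},\zeta_{j,D}\rangle$ is $\pm1$ if $(j',D')=(j,D)$ and zero otherwise. The classes $\eps\zeta_{j,D}$ are positive by Lemma \ref{lem:lens_positive}. Subtracting multiples of them, with coefficients divisible by $p$, arranges that all the numbers $\langle\omega_{j,D},z\rangle$ vanish.

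Taking $D=\{2,\ldots,r\}$ shows that $\rho(z)$ now has trivial image in integral homology. Its image in $\widetilde{ko}_*(BC_k)$ is therefore divisible by $\beta$. The map $\om_*(BC_k)\to\widetilde{ko}_*(BC_k)$ and the operation $-\cap y$ are surjective. So, by (\ref{eqn:diagonal}), there is $u\in\om_{n-4}(BC_k)$ such that $z-\eps\Delta_*(\beta u)$ satisfies the first condition of Corollary \ref{cor:detection}. The class $\beta u$ is positive by Lemma \ref{lem:cyclic}, and subtracting it changes no number $\langle\omega,z\rangle$.

It remains to check the second condition when some $\omega_i$ equals $c_iy_i^3$. If this occurs for an index $i>s$, the number vanishes, since $k$ divides $c_i$. Otherwise the number is a multiple of $(k/p)\langle\omega,z\rangle$ with $\omega$ admissible, and it vanishes since $z$ is reduced.
\end{proof}

\subsection{Negligible classes}

The classes $h_j$ are not represented by closed manifolds. They can nevertheless be used as multipliers, in the following sense.

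\begin{defn}
An element of $\pi_*\mm_U$ is \emph{negligible} if it is a sum of external products $\bar u\otimes\xi$, where $1\in U'\subset U$, the class $u\in\om_*(Y_{U'})$ is positive and $\xi\in\pi_*\big(\bigwedge_{i\in U\setminus U'}\cc_i\big)$ is arbitrary.
\end{defn}

The external product of a negligible element with any element in the homotopy of further factors $\cc_i$ is again negligible.

\begin{prop}\label{prop:negligible}
If $z\in\om_*(Y)$ and $\bar z$ is negligible, then $z$ is positive.
\end{prop}

\begin{proof}
Let $R_i=ko\wedge(BC_{k_i})_+$, so that $R=ko\wedge BA_+$ is the smash product of the $R_i$. Put $\kk_1=R_1$ and $\kk_i=R_i/(\beta\ell_0,\ell_1,\ell_2,\ldots)$ for $i\geq2$. Then $\kk=\bigwedge_i\kk_i$ is the quotient of $R$ by a sequence of positive classes.

For $i\geq2$, the composite $B_i\to R_i\to\kk_i$ kills $\beta\ell_0$ and the $\ell_j$ with $j\geq1$, hence extends over $\cc_i$. The resulting map $\mm_{\{1,\ldots,r\}}\to\kk$ sends $\bar z$ to the image of $z$. It sends $\bar u\otimes\xi$ to a multiple of $u$ in the $\pi_*R$-module $\pi_*\kk$. So the image of $z$ has the form $\sum_{a=1}^Nu_a\xi_a$, with each $u_a$ positive. It dies in $\kk\wedge_RR/(u_1,\ldots,u_N)$, and Proposition \ref{prop:quotient} applies.
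\end{proof}

\begin{nota}
Let $m=(m_2,\ldots,m_r)$, with each $m_i\in\{0,2,3,4,\ldots\}$. Write $\sigma(m)=\{i:m_i\neq0\}$, and let $U(m)$ be its complement in $\{1,\ldots,r\}$. Put $y^m=\prod_iy_i^{m_i}$, and let $h^m$ be the external product of the classes $h_{m_i}\in\pi_*\cc_i$, for $i\in\sigma(m)$. For $z\in\om_*(Y)$, let $z_m\in\om_*(Y_{U(m)})$ be obtained by applying $y_i^{m_i}$ to the $i$th factor, for each $i\in\sigma(m)$.
\end{nota}

\begin{lem}\label{lem:inversion}
For $z\in\om_*(Y)$, there is an identity
\[
w(z)=\sum_m(-1)^{|\sigma(m)|}\ \overline{z_m}\otimes h^m.
\]
\end{lem}

\begin{proof}
The sum is finite for degree reasons. By Lemma \ref{lem:C}(1), $\bar z=\sum_mw(z_m)\otimes h^m$. Expand each $\overline{z_m}$ in the same way. On the right hand side, the term $w(z_m)\otimes h^m$ then has coefficient $\sum_{S\subset\sigma(m)}(-1)^{|S|}$, which is zero unless $m=0$.
\end{proof}

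The last ingredient is a calculation in rank two.

\begin{lem}\label{lem:rank_two}
Let $l\geq2$ and $j\geq2$, and consider $e_1\otimes h_j\in\pi_{2j+1}\mm_{\{1,l\}}$.
\begin{enumerate}
\item If $k_l>k$, then $e_1\otimes h_j$ is negligible.
\item If $k_l=k$, then $p\,e_1\otimes h_j$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Work with the group $C_k\times C_{k_l}$. Define $\phi:C_{k_l}\to C_k\times C_{k_l}$ by $\phi(a)=(a^{k_l/k},a)$ in the first case, and by $\phi(a)=(a,a^p)$ in the second. Choose $u\in\om_{2j+1}(BC_k)$ with $u\cap y=\rho(\eps\phi_*\ell_j)$, and put
\[
\zeta=\eps(\phi_*\ell_j-\Delta_*u).
\]
This class is positive by Lemma \ref{lem:cyclic}. By (\ref{eqn:diagonal}), $\rho(\zeta)=0$, hence $w(\zeta)=0$ by Corollary \ref{cor:detection}. Therefore
\[
\bar\zeta=\sum_{i=2}^j\overline{\zeta_i}\otimes h_i,\qquad\zeta_i\in\om_{2(j-i)+1}(BC_k).
\]
For $i<j$, the class $\zeta_i$ is positive, whereas $\zeta_j=c\,e_1$ with $c=\langle x_1y_l^j,\zeta\rangle$. Thus $c\,e_1\otimes h_j$ is negligible.

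To calculate $c$, note that
\[
\langle x_1y_l^j,\Delta_*u\rangle=\langle xy^{j-1},u\cap y\rangle=\langle x_1y_1^{j-1}y_l,\phi_*\ell_j\rangle,
\]
so that $c=\langle x_1y_l(y_l^{j-1}-y_1^{j-1}),\phi_*\ell_j\rangle$. In both cases $\phi^*x_1=x$ modulo $k$. In the first case, $\phi^*y_1=(k_l/k)y$ and $\phi^*y_l=y$, so $c=1-(k_l/k)^{j-1}$ is a unit. In the second, $\phi^*y_1=y$ and $\phi^*y_l=py$, so $c=p(p^{j-1}-1)$ is $p$ times a unit.
\end{proof}

\section{Positive scalar curvature}

\subsection{The case of a smash product}

The results of Sections \ref{sect:milnor} and \ref{sect:ossa} combine to show that, above its bottom degree, the bordism of $Y$ is entirely positive.

\begin{thm}\label{thm:smash}
Let $p$ be an odd prime and let $k_1,\ldots,k_r>1$ be powers of $p$. For $n>r$, every class in $\om_n(BC_{k_1}\wedge\cdots\wedge BC_{k_r})$ is positive.
\end{thm}

\begin{proof}
The proof is by induction on $r$; the case $r=1$ is Lemma \ref{lem:cyclic}. For $r\geq2$, Proposition \ref{prop:normal_form} shows that it suffices to consider a reduced class $z$ with $w(z)=0$. Lemma \ref{lem:inversion} then gives
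\[
\bar z=-\sum_{m\neq0}(-1)^{|\sigma(m)|}\ \overline{z_m}\otimes h^m.
\]
By Proposition \ref{prop:negligible}, it is enough to show that each term is negligible.

Fix $m\neq0$. If the degree of $z_m$ is less than $|U(m)|$, then $z_m=0$. If it is greater, then $z_m$ is positive by the inductive hypothesis, and the term is negligible by definition. In the remaining case, (\ref{eqn:bottom}) gives
\[
z_m=c\,e_{U(m)},\qquad c=\pm\langle x_{U(m)}y^m,z\rangle.
\]
For any $l\in\sigma(m)$, the term is thus an external product with a factor $c\,e_1\otimes h_{m_l}\in\pi_*\mm_{\{1,l\}}$.

If $\sigma(m)$ contains an index $l>s$, this factor is negligible by Lemma \ref{lem:rank_two}(1). Otherwise the monomial $x_{U(m)}y^m$ is admissible. Since $z$ is reduced, $p$ divides $c$, and Lemma \ref{lem:rank_two}(2) applies.
\end{proof}

\subsection{The Gromov--Lawson--Rosenberg conjecture}\label{subsect:glr}

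Bordism groups are no longer localized.

\begin{thm}\label{thm:glr}
Let $M$ be a closed connected spin manifold of dimension $n\geq5$ with fundamental group $\pi\cong\zed^d\times A$, where $A$ is a finite abelian group of odd order. If $M$ is atoral, the following conditions are equivalent:
\begin{enumerate}
\item $M$ admits a metric of positive scalar curvature;
\item the index of $M$ in $KO_n(C^*\pi)$ is zero;
\item the class of $M$ in $KO_n(B\zed^d)$ is zero.
\end{enumerate}
In particular, when $\pi$ is finite, an atoral $M$ admits positive scalar curvature if and only if $\alpha(M)=0$.

Without the hypothesis of atorality, condition (3) implies that $[M]\in\Omega_n(B\pi)$ is the sum of a positive class and a linear combination of classes represented by $n$-tori.
\end{thm}

\begin{proof}
Condition (1) implies (2) by Theorem \ref{thm:known}(1). Condition (2) implies (3) by naturality for $\pi\to\zed^d$, since the assembly map of $\zed^d$ is an isomorphism.

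Assume (3). The stable splitting of $B\pi=T^d\times BA$ gives
\[
[M]=\sum_{I\subset\{1,\ldots,d\}}[T^I]\times\Big(N_I+\sum_p\sum_Uz_{I,p,U}\Big).
\]
Here $N_I\in\Omega_{n-|I|}$, and $z_{I,p,U}\in\om_{n-|I|}(Y_U)$, where $U$ runs over the non-empty sets of factors in a cyclic decomposition of the Sylow $p$-subgroup of $A$. In the corresponding splitting of $KO_n(T^d)$, the components of the class of $M$ are the $\alpha(N_I)$. They vanish, so each $N_I$ is positive by Theorem \ref{thm:known}(2).

The class $z_{I,p,U}$ is zero if $|I|+|U|>n$, and is positive by Theorem \ref{thm:smash} if $|I|+|U|<n$. If $|I|+|U|=n$, then $z_{I,p,U}=c\,e_U$ by (\ref{eqn:bottom}), and $[T^I]\times e_U$ is the class of an $n$-torus. This proves the final statement.

The coefficient $c$ lies in $\zed/q$, where $q$ is the smallest order of a factor in $U$. Up to sign, it is the value on $[M]$ of the product of $x_U$ with the classes in $H^1(T^d;\zed/q)$ indexed by $I$. This is an $n$-fold product of classes of degree one. If $M$ is atoral, then $c=0$, so $[M]$ is positive and Theorem \ref{thm:known}(1) gives (1).
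\end{proof}

\begin{cor}\label{cor:rank}
Let $\pi$ be an abelian group without $2$-torsion which is generated by $r$ elements. The Gromov--Lawson--Rosenberg conjecture holds for $\pi$ in all dimensions $n\geq\max(5,r+1)$. In particular, it holds in all dimensions $n\geq5$ if $r\leq4$.
\end{cor}

\begin{proof}
For odd $q$, the group $H^1(M;\zed/q)=\mathrm{Hom}(\pi,\zed/q)$ is generated by $r$ elements, and the cup product on it is alternating. Hence $M$ is atoral when $n>r$.
\end{proof}

\begin{cor}\label{cor:sylow}
Let $M$ be a closed connected spin manifold of dimension $n\geq5$ with finite fundamental group, whose Sylow subgroups of odd order are abelian of rank less than $n$. Then $M$ admits positive scalar curvature if and only if the covering associated to a Sylow $2$-subgroup does.
\end{cor}

\begin{proof}
By the induction theorem of \cite{ks}, $M$ admits positive scalar curvature if and only if, for every prime $p$, the covering $M_p$ associated to a Sylow $p$-subgroup $G_p$ does. Suppose that $M_2$ does, so that $\alpha(\widetilde M)=0$ for the universal cover. For $p$ odd, $\om_*(BG_p)$ is odd torsion and $ko_*$ has no odd torsion. Hence $\alpha(\widetilde M)=|G_p|\,\alpha(M_p)$, and $\alpha(M_p)=0$. The manifold $M_p$ is atoral, as in Corollary \ref{cor:rank}, so Theorem \ref{thm:glr} applies to it.
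\end{proof}

\begin{rem}\
\begin{enumerate}
\item The bound $r\leq4$ in Corollary \ref{cor:rank} cannot be improved, by the counterexample \cite{schick} for $\zed^4\times\zed/3$.
\item At odd primes, spin bordism and oriented bordism coincide. Theorem \ref{thm:smash} therefore also gives another proof of the non-spin theorem of \cite{hanke2}.
\end{enumerate}
\end{rem}

\end{document}
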